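\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Hm}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cG}{\mathcal{G}}

\title[Almost global solutions of the eikonal equation]{The rays, the fans and the rigidity of almost global solutions of the eikonal equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study solutions of $|\nabla u|=1$ in $\R^n$ that are differentiable outside a closed set of vanishing $\lceil n/2\rceil$-dimensional Hausdorff measure. Such a solution is convex or concave, unless $n$ is odd and the solution belongs to an explicit finite-dimensional family, singular along a pair of focal quadrics. The exponent is optimal in every dimension. This extends the Liouville theorem of Caffarelli and Crandall, which requires a singular set of zero length. In $\R^3$ it gives Friedel's law of focal conics for entire solutions, with no regularity assumed of the singular set.
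\end{abstract}

\maketitle

\section{Introduction}

The eikonal equation $|\nabla u|=1$ describes wave fronts in optics, the layers of a smectic liquid crystal, and the distance to a closed set. Its only differentiable solutions on the whole of $\R^n$ are affine. Every other entire solution has singularities, and one would like to know how far their size determines it. Caffarelli and Crandall \cite{CC} proved that a solution which is differentiable outside a closed set of zero length is affine or has the form $c\pm|x-a|$. In the plane this is the natural threshold, because a fold has positive length. Rigidity theorems of a similar kind, with a kinetic equation in place of the size condition, are found in \cite{JOP} and \cite{BI}. They too lead to point singularities only.

In space there is room between points and folds, and it is occupied by the line defects that are actually seen in smectics. Friedel and Grandjean \cite{FG} observed that these come as pairs of focal conics. The classical explanation, which goes back to Dupin and Maxwell \cite{Maxwell}, is that a smooth surface whose two focal sheets degenerate to curves is a cyclide; see \cite{CR} and \cite{Pinkall} for smooth hypersurfaces of any dimension. That argument does not give a Liouville theorem. It differentiates the principal curvatures, whereas the level sets of a solution are merely $C^{1,1}$. A small closed set need not consist of curves. Finally, the argument is local, so it does not prevent pieces of different cyclides from being glued together.

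The main result of this paper, Theorem~\ref{main}, determines how large the singular set may be before rigidity is lost. If it is closed and has vanishing $\lceil n/2\rceil$-dimensional measure, then the solution is convex or concave, or else $n$ is odd and the solution arises from one of two explicit models by a similarity of Minkowski space. Example~\ref{sharp} shows that the exponent cannot be raised in any dimension, and Example~\ref{packing} shows that closedness is needed. We have not seen the statement formulated as a conjecture, and we know of no earlier theorem of this kind that admits an arbitrary singular set of positive length. Unlike \cite{CC}, we treat only the Euclidean norm.

The proof shows that the characteristics ending at a typical singular point form a piece of a round sphere. Relations between the dimension of a singular set and the family of minimising segments are known for smooth cut loci \cite{IT} and for medial axes of definable sets \cite{Bialozyt}, and singular sets of general distance functions are studied in \cite{MT}. Our solutions are not assumed to be definable or semiconcave. In place of these properties we use a principle saying that certain local minima on a level set are global. It is a relative of the spherical two-piece property of Banchoff \cite{Banchoff} and Kuiper \cite{Kuiper}.

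Throughout, $n\ge2$ and $\Hm^k$ is the $k$-dimensional Hausdorff outer measure. We write $\mathbb{B}(a,r)$ for a closed ball and $\mathbb{S}(a,r)$ for its boundary. A \emph{round $m$-sphere} is a sphere of positive radius in an affine subspace of dimension $m+1$.

By an \emph{almost global solution} we mean a differentiable function $u\colon\R^n\setminus S\to\R$ with $|\nabla u|=1$, where $S$ is closed and $\Hm^{n-1}(S)=0$. We put $\nu:=\nabla u$. For $1\le m\le n-1$ we shall use the hypothesis
\begin{equation}\tag{$H_m$}\label{Hm}
\Hm^{n-m}(S)=0.
\end{equation}

Note that almost every line of a given direction misses $S$. Approximating a segment by parallel ones, we see that $u$ is $1$-Lipschitz. It therefore has a unique $1$-Lipschitz extension to $\R^n$, which is also denoted by $u$.

\section{The rays and their ends}

We start from the local theory of differentiable solutions, which is due to Caffarelli and Crandall \cite{CC}. A short proof is given by Ignat \cite{Ignat}.

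\begin{thm}[Caffarelli, Crandall]\label{local}
Let $u$ be differentiable with $|\nabla u|=1$ in an open set. Then $\nabla u$ is locally Lipschitz there, and every point $x$ of the set satisfies $u(x+t\nabla u(x))=u(x)+t$ for all $t$ close to $0$.
\end{thm}

From now on $u$ is an almost global solution. An oriented segment $[a,b]$, $a\neq b$, is \emph{calibrated} if $u(b)-u(a)=|b-a|$. For $x\notin S$ let
$$\tau_\pm(x):=\sup\{t\ge0\mid u(x\pm t\nu(x))=u(x)\pm t\}\in(0,\infty].$$
The points $x+t\nu(x)$ with $-\tau_-(x)\le t\le\tau_+(x)$ form the \emph{ray} through $x$. Its \emph{ends} are the points $e_\pm(x):=x\pm\tau_\pm(x)\nu(x)$, defined when $\tau_\pm(x)$ is finite. Replacing $u$ by $-u$ exchanges the two ends, so most statements will be given for $e_+$ only.

\begin{lem}\label{basic}
The following properties hold.
\begin{enumerate}
\item Subsegments of a calibrated segment $[a,b]$ are calibrated, and $\nabla u=(b-a)/|b-a|$ at each point of $[a,b]$ where $u$ is differentiable.
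\item If $[a,b]$ and $[b,b']$ are calibrated, they have the same direction and $[a,b']$ is calibrated.
\item The functions $\tau_\pm$ are upper semicontinuous on $\R^n\setminus S$, and all ends of rays lie in $S$.
\end{enumerate}
\end{lem}
\begin{proof}
Both (1) and (2) are equality cases of the Lipschitz inequality. The semicontinuity follows from the continuity of $u$ and $\nu$. If an end were outside $S$, then (1) and Theorem~\ref{local} would prolong the ray.
\end{proof}

\begin{prop}\label{unbounded}
If no ray is bounded, then $u$ or $-u$ is a supremum of affine functions with unit gradients. In particular, $u$ is convex or concave.
\end{prop}
\begin{proof}
Put $\ell_x(y):=u(x)+\langle\nu(x),y-x\rangle$. If $\tau_+(x)=\infty$, then $u(y)\ge u(x)+t-|x+t\nu(x)-y|$ for all $t>0$, and letting $t\to\infty$ gives $u\ge\ell_x$. In the same way $\tau_-(x')=\infty$ gives $u\le\ell_{x'}$.

Every point outside $S$ is of at least one of these two kinds. If both kinds occur, then $\ell_x\le\ell_{x'}$ forces $\nu(x)=\nu(x')$ for every such pair. Hence $\nu$ is constant and $u$ is affine. If only the first kind occurs, then $\sup_x\ell_x$ is a $1$-Lipschitz function equal to $u$ on a dense set, hence everywhere. The remaining case is symmetric.
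\end{proof}

To study bounded rays we look at a level set $\Sigma:=\{u=c\}\setminus S$. It is a hypersurface, locally of class $C^{1,1}$, with unit normal $\nu$. The words ``almost every'' on $\Sigma$ refer to $\Hm^{n-1}$. We call $x\in\Sigma$ a \emph{point of second order} if $\nu|_\Sigma$ is differentiable at $x$. Almost every point is such. The operator $W_x:=-d\nu_x$ on $T_x\Sigma$ is then symmetric, with eigenvalues $\kappa_1(x)\ge\dots\ge\kappa_{n-1}(x)$. If $y_i$ are the components of $y-x$ along corresponding orthonormal eigenvectors, then
\begin{equation}\label{taylor}
2\langle\nu(x),y-x\rangle=\sum_i\kappa_i(x)y_i^2+o(|y-x|^2),\qquad y\in\Sigma.
\end{equation}
For finite $t\le\tau_+(x)$ we have $u>c$ in the interior of $\mathbb{B}(x+t\nu(x),t)$. Thus $\kappa_1(x)\le1/\tau_+(x)$. The next lemma says that rays can end in a small set only by focusing in many directions.

\begin{lem}\label{multiplicity}
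Let $1\le j\le n-1$ and let $Z\subset\R^n$ satisfy $\Hm^{n-j}(Z)=0$. Then $\kappa_j(x)=1/\tau_+(x)$ for almost every $x\in\Sigma$ such that $\tau_+(x)<\infty$ and $e_+(x)\in Z$.
\end{lem}
\begin{proof}
We may assume that $Z$ is Borel, and work in a graph chart $\phi$ of $\Sigma$ defined on an open subset of $\R^{n-1}$. Put $\Phi(\xi,t):=\phi(\xi)+t\nu(\phi(\xi))$.

Let $x=\phi(\xi)$ be a point of second order with $e_+(x)\in Z$ and $\kappa_j(x)<1/\tau$, where $\tau=\tau_+(x)$. The operator $I-\tau W_x$ has rank at least $n-j$. Hence $(I-\tau W_x)\,d\phi_\xi$ is injective on some coordinate subspace $L\subset\R^{n-1}$ of dimension $n-j$. For a fixed $L$ such points $\xi$ form a Borel set $N_L$, and it suffices to show that this set is null.

Let $P$ be a translate of $L$, and put
$$N:=\{(\xi,\tau_+(\phi(\xi)))\mid\xi\in N_L\cap P\}.$$
At each point $p\in N$ the restriction of $\Phi$ to $P\times\R$ is differentiable, with differential
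$$(v,\sigma)\mapsto(I-\tau W_x)\,d\phi_\xi v+\sigma\nu(x).$$
This map is injective. So there is $i\in\mathbb{N}$ such that $|\Phi(p')-\Phi(p)|\ge|p'-p|/i$ for all $p'\in P\times\R$ within distance $1/i$ of $p$. Consequently $N$ is a countable union of sets on which $\Phi$ has a Lipschitz inverse. Since $\Phi(N)\subset Z$, we get $\Hm^{n-j}(N)=0$, and so $\Hm^{n-j}(N_L\cap P)=0$. Fubini's theorem ends the proof.
\end{proof}

\begin{cor}\label{count}
Assume \eqref{Hm}. If $u$ has a bounded ray, then $2m\le n-1$.
\end{cor}
\begin{proof}
By Lemma~\ref{basic}(3), the points of $\R^n\setminus S$ with bounded rays form an open set. It meets some level set $\Sigma$ in a set of positive measure. Apply Lemma~\ref{multiplicity} with $Z=S$ to $u$ and to $-u$. Almost everywhere on that set we obtain
\begin{equation}\label{two}
\kappa_m=1/\tau_+>0>-1/\tau_-=\kappa_{n-m}.
\end{equation}
Hence $m<n-m$.
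\end{proof}

Lemma~\ref{multiplicity} holds only almost everywhere, but it has a consequence at every point of $\Sigma$. We derive it from Jensen's lemma \cite[Lemma~A.3]{CIL}, in the following form. If a semiconvex function has a strict local maximum at a point, then every neighbourhood of that point contains a set of positive measure on which the Hessian exists and is negative semidefinite.

\begin{thm}\label{global}
Assume \eqref{Hm}. Let $F(y)=|y|^2+Q(y)+\ell(y)$, where $\ell$ is affine and $Q$ is a nonnegative quadratic form of rank at most $m-1$. Suppose that $F|_\Sigma$ has a local minimum at $x$ and that $\langle\nabla F(x),\nu(x)\rangle<0$. Then
$$F(y)\ge F(x)+Q(y-x)\qquad\text{whenever }u(y)\le c.$$
\end{thm}
\begin{proof}
We have $\nabla F(x)=-2t\nu(x)$ for some $t>0$. Therefore
\begin{equation}\label{expand}
F(y)-F(x)=|y-x-t\nu(x)|^2-t^2+Q(y-x).
\end{equation}
It is enough to prove that $\tau_+(x)\ge t$. Indeed, $u(y)\le c$ then implies $|y-x-t\nu(x)|\ge u(x+t\nu(x))-u(y)\ge t$.

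Write $\Sigma$ near $x$ as $\{x+\xi+\varphi(\xi)\nu(x)\}$, where $\xi\in T_x\Sigma$ and $\varphi$ is a $C^{1,1}$ function with $\varphi(\xi)=O(|\xi|^2)$. By \eqref{expand} and local minimality,
$$2t\varphi(\xi)\le|\xi|^2+Q(\xi)+O(|\xi|^3).$$
So for each $\varepsilon>0$ the function $2t\varphi(\xi)-(1+\varepsilon)|\xi|^2-Q(\xi)$ has a strict local maximum at $0$. Jensen's lemma provides $\xi_i\to0$ with
$$t\,D^2\varphi(\xi_i)(v,v)\le(1+\varepsilon)|v|^2+Q(v),\qquad v\in T_x\Sigma.$$
By Lemma~\ref{multiplicity} we can require in addition that the corresponding points $x_i\in\Sigma$ are of second order and satisfy $\tau_+(x_i)=\infty$ or $\kappa_m(x_i)=1/\tau_+(x_i)$.

The form $Q$ vanishes on a subspace of $T_x\Sigma$ of codimension at most $m-1$. Hence the $m$-th largest eigenvalue of $D^2\varphi(\xi_i)$ is at most $(1+\varepsilon)/t$. As $\nabla\varphi(\xi_i)\to0$ and $D^2\varphi$ is bounded, it follows that $\limsup\kappa_m(x_i)\le(1+\varepsilon)/t$. Thus $\liminf\tau_+(x_i)\ge t/(1+\varepsilon)$. Upper semicontinuity gives $\tau_+(x)\ge t/(1+\varepsilon)$, and $\varepsilon$ was arbitrary.
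\end{proof}

\section{The fans of rays}

We now examine the set of all calibrated segments that arrive at one point.

\begin{dfn}
For $z\in\R^n$ and $r>0$, the \emph{fan} of $z$ of radius $r$ is
$$K(z,r):=\{y\in\mathbb{S}(z,r)\mid u(y)=u(z)-r\}.$$
If $x\notin S$ and $\tau_+(x)<\infty$, we write $K_+(x):=K(e_+(x),\tau_+(x))$. The analogous set for $-u$ is denoted by $K_-(x)$.
\end{dfn}

Put $c=u(z)-r$. Every point of $X:=\{u\le c\}$ is at distance at least $r$ from $z$, so a nonempty fan is exactly the set of points of $X$ nearest to $z$. To find its shape we perturb $|y-z|^2$ and pass, at first order, to a minimum problem on the fan itself. This passage underlies the formula of von Mises \cite{Mises} for the derivative of a distance function, and it is used in \cite{Bialozyt} to estimate tangent cones of medial axes from below.

\begin{thm}\label{open}
Assume \eqref{Hm}. Suppose that $K=K(z,r)$ has at least two points and lies in a round $m$-sphere $\Omega\subset\mathbb{S}(z,r)$. Then $K\setminus S$ is open in $\Omega$.
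\end{thm}
\begin{proof}
Suppose that some $x\in K\setminus S$ is not interior to $K$ in $\Omega$. Take $p\in\Omega\setminus K$ close to $x$, and let $e$ be a point of $K$ nearest to $p$. Then $e\notin S$, and $e$ is neither $p$ nor its antipode in $\Omega$. So the projection of $e-p$ onto $T_e\Omega$ is a positive multiple of a unit vector $w$. Put $s(y):=\langle w,y-e\rangle$, and let $h(y)$ be the projection of $y-e$ onto the $(m-1)$-dimensional space $T_e\Omega\cap w^\perp$.

For $y\in\Omega$ near $e$ we have $y-e=sw+h+O(|y-e|^2)$ and $|y-e|^2\le2(s^2+|h|^2)$. For $y\in K$ the inequality $|y-p|\ge|e-p|$ reads
$$2\langle e-p,y-e\rangle+|y-e|^2\ge0.$$
Hence $s\ge-C(s^2+|h|^2)$ on $K$ near $e$, for some constant $C$. When $s$ is negative and small this gives $|s|\le2C|h|^2$. Thus $s\ge|s|-4C|h|^2$ on $K$ near $e$.

Fix $e'\in K\setminus\{e\}$ and $0<\delta<\min\{1,|e'-e|\}$. With $M:=4C+3$ define
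$$g(y):=\delta s(y)-2\langle z-e,y-e\rangle+M|h(y)|^2.$$
On $\mathbb{S}(z,r)$ we have $2\langle z-e,y-e\rangle=|y-e|^2$. Therefore $g\ge\delta|s|-2s^2+|h|^2$ on $K$ near $e$. Choose $\rho>0$ such that $\mathbb{B}(e,\rho)$ misses $S$ and $g>0$ on $K\cap\mathbb{B}(e,\rho)\setminus\{e\}$.

Let $\Sigma$ be the level set through $e$. For $\varepsilon>0$ let $y_\varepsilon$ minimise
$$F_\varepsilon(y):=|y-z|^2+\varepsilon g(y)$$
on the compact set $\Sigma\cap\mathbb{B}(e,\rho)$. We have $F_\varepsilon(y_\varepsilon)\le F_\varepsilon(e)=r^2$ and $|y_\varepsilon-z|\ge r$. So every limit point of $y_\varepsilon$ as $\varepsilon\to0$ lies in $K$ and satisfies $g\le0$. This proves $y_\varepsilon\to e$. In particular, $y_\varepsilon$ is a local minimum on $\Sigma$ for small $\varepsilon$, and $\langle\nabla F_\varepsilon(y_\varepsilon),\nu(y_\varepsilon)\rangle\to-2r$. Theorem~\ref{global} now yields
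\begin{align*}
r^2+\varepsilon g(e')&\ge F_\varepsilon(y_\varepsilon)+\varepsilon M|h(e')-h(y_\varepsilon)|^2\\
&\ge r^2+\varepsilon g(y_\varepsilon)+\varepsilon M|h(e')-h(y_\varepsilon)|^2.
\end{align*}
Subtract $r^2$, divide by $\varepsilon$ and let $\varepsilon\to0$. We get $g(e')\ge M|h(e')|^2$, that is, $\delta\langle w,e'-e\rangle\ge|e'-e|^2$. This contradicts the choice of $\delta$.
\end{proof}

The extreme case $m=n-1$ gives back the Euclidean Liouville theorem of \cite{CC}.

\begin{cor}
If $\Hm^1(S)=0$, then $u$ is affine or $u(x)=u(z)\pm|x-z|$ for some $z$.
\end{cor}
\begin{proof}
By Corollary~\ref{count} and Proposition~\ref{unbounded} we may assume that $u$ is convex. If it is differentiable everywhere, we can take $S=\emptyset$. All rays are then lines, and $u$ is affine by the proof of Proposition~\ref{unbounded}. Otherwise $u$ has two unit subgradients at some point $z$. The closed set
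$$\Theta:=\{\theta\in\mathbb{S}(0,1)\mid u(z+t\theta)=u(z)+t\text{ for all }t\ge0\}$$
contains both. For $\theta\in\Theta$ choose $r>0$ with $z+r\theta\notin S$. Theorem~\ref{open}, applied to $-u$, gives $u(z+r\theta')=u(z)+r$ for all unit vectors $\theta'$ near $\theta$, and $\theta'\in\Theta$ by convexity. So $\Theta$ is also open, and it is the whole sphere.
\end{proof}

For smaller $m$ the two assumptions of Theorem~\ref{open} have to be verified. We begin with the existence of a second point in the fan.

\begin{lem}\label{second}
Assume \eqref{Hm} with $m\le n-2$. Let $x\in\Sigma$ be a point of second order with $r:=\tau_+(x)<\infty$ and $\kappa_m(x)=1/r>\kappa_{m+1}(x)$. Then $K_+(x)\ne\{x\}$.
\end{lem}
\begin{proof}
Suppose that $K_+(x)=\{x\}$. Put $x=0$ and $z=e_+(x)$, and use the coordinates of \eqref{taylor}. The function
$$f(y):=|y-z|^2-r^2=|y|^2-2\langle z,y\rangle$$
is positive on $\Sigma\setminus\{0\}$, and on $\Sigma$ we have
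$$f(y)=\sum_{i>m}(1-r\kappa_i)y_i^2+o(|y|^2),$$
where all the coefficients in the sum are positive. Let $Q(y):=y_2^2+\dots+y_m^2$, so that $Q=0$ if $m=1$. Consider
\begin{align*}
F_{\varepsilon,\eta}(y)&:=f(y)-2\varepsilon\langle z,y\rangle+2\varepsilon Q(y)+\eta y_1\\
&\phantom{:}=(1+\varepsilon)f(y)-\varepsilon|y|^2+2\varepsilon Q(y)+\eta y_1.
\end{align*}

There are $\rho,\gamma>0$ such that $O:=\Sigma\cap\mathbb{B}(0,\rho)$ is compact, $\langle z-y,\nu(y)\rangle>r/2$ on $O$, and every $y\in O$ with $y_1=0$ satisfies $2Q(y)\ge|y|^2$ or $f(y)\ge\gamma|y|^2$. To see the last property, note that $y_1=0$ and $2Q(y)<|y|^2$ imply $\sum_{i>m}y_i^2\ge|y|^2/3$ for $y\in\Sigma$ near $0$.

Fix a small $\varepsilon\in(0,\gamma)$. Then $F_{\varepsilon,0}$ is positive on $O\cap\mathbb{S}(0,\rho)$ and nonnegative on $O\cap\{y_1=0\}$. Along a curve in $\Sigma$ tangent to the $y_1$-axis at $0$ it equals $-\varepsilon y_1^2+o(y_1^2)$. So it takes negative values on both halves $O^\pm:=O\cap\{\pm y_1\ge0\}$. These three sign properties persist for $F_{\varepsilon,\eta}$ with small $\eta$.

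It follows that the minimum $\mu^\pm(\eta)$ of $F_{\varepsilon,\eta}$ on $O^\pm$ is attained only at points with $y_1\neq0$ and $|y|<\rho$. Such points are local minima on $\Sigma$, and $\langle\nabla F_{\varepsilon,\eta},\nu\rangle<0$ there because $\varepsilon$ and $\eta$ are small. By Theorem~\ref{global} they are global minima, so $\mu^+(\eta)=\mu^-(\eta)$ for all small $\eta$. This is impossible, since $\mu^+(\eta)>\mu^+(0)$ and $\mu^-(\eta)<\mu^-(0)$ for $\eta>0$.
\end{proof}

\begin{thm}\label{round}
Assume \eqref{Hm} with $m\le n-2$. For almost every $x\in\Sigma$ such that $\tau_+(x)<\infty$ and $\kappa_{m+1}(x)<1/\tau_+(x)$, the set $K_+(x)\setminus S$ is an open subset of a round $m$-sphere. Its tangent space at $x$ is the eigenspace of $W_x$ for the eigenvalue $1/\tau_+(x)$.
\end{thm}
\begin{proof}
Let $X=\{u\le c\}$. The function
$$\psi(z):=\sup_{y\in X}\big(\langle z,y\rangle-|y|^2/2\big)$$
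is finite and convex, and $\partial\psi(z)$ contains every point of $X$ nearest to $z$. By \cite{AAC}, the set where the subdifferential of a convex function on $\R^n$ has dimension at least $k$ is countably $\Hm^{n-k}$-rectifiable. Hence $Z:=\{\dim\partial\psi\ge m+2\}$ satisfies $\Hm^{n-m-1}(Z)=0$.

Lemma~\ref{multiplicity} with $j=m+1$ shows that $e_+(x)\notin Z$ for almost every $x$ under consideration. Then $K_+(x)$ lies in an affine subspace of dimension $m+1$. The same lemma with $j=m$ and the set $S$ shows that Lemma~\ref{second} applies to almost every such $x$. So $K_+(x)$ has at least two points and lies in a round $m$-sphere, and Theorem~\ref{open} gives the first assertion.

On $K_+(x)\setminus S$ we have $\nu(y)=(e_+(x)-y)/\tau_+(x)$. Thus the tangent space at $x$ is contained in the eigenspace, and both have dimension $m$.
\end{proof}

\section{The rigidity of the solutions}

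In this section we regard the graph $\Gamma$ of $u$ as a subset of the Minkowski space $\R^{n,1}$, with the quadratic form $q(x,t)=|x|^2-t^2$. Orthogonality in $\R^{n,1}$ refers to $q$. The part of $\Gamma$ lying over $S$ is denoted by $\widehat S$. Any two points $a,b\in\Gamma$ satisfy $q(b-a)\ge0$, and in case of equality the segment $[a,b]$ lies in $\Gamma$. The description of focal conic domains by null separated sets and Lorentz transformations is taken from Alexander, Chen, Matsumoto and Kamien \cite{ACMK}. It is an affine form of the Lie sphere description of cyclides \cite{Pinkall}.

Let $\cG$ be the group generated by the translations, dilations and Lorentz transformations of $\R^{n,1}$, the reversal of time included.

\begin{lem}\label{lorentz}
For every $g\in\cG$, the set $g\Gamma$ is the graph of an almost global solution whose exceptional set is the projection of $g\widehat S$. Hypothesis \eqref{Hm} is preserved.
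\end{lem}
\begin{proof}
A set is the graph of a $1$-Lipschitz function on $\R^n$ if and only if it meets every timelike line exactly once. On an open set, this function is a $C^1$ solution of the eikonal equation if and only if the corresponding part of the graph is a $C^1$ hypersurface with null tangent hyperplanes. Both conditions are invariant under $\cG$. The map induced by $g$ on $\R^n$ is a bi-Lipschitz homeomorphism, so it preserves closed sets and $\Hm^{n-m}$-null sets.
\end{proof}

\begin{ex}[The two models]\label{models}
Let $n=2m+1$. The \emph{elliptic pair} is given, in coordinates $(\xi,\eta,t)\in\R^{m+1}\times\R^m\times\R$, by
$$\cA=\{|\xi|=1,\ \eta=0,\ t=0\},\qquad\cB=\{\xi=0,\ t=\sqrt{1+|\eta|^2}\}.$$
For the \emph{parabolic pair} take $(\xi,\eta,\zeta,t)\in\R^m\times\R^m\times\R\times\R$ and put $s=t+\zeta$, $w=t-\zeta$. Then $q=|\xi|^2+|\eta|^2-sw$, and we set
$$\cA=\{\eta=0,\ s=0,\ w=-|\xi|^2\},\qquad\cB=\{\xi=0,\ s=1,\ w=|\eta|^2\}.$$

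In both cases $\cA$ and $\cB$ are connected $m$-manifolds whose chords and tangent spaces are spacelike. For $a\in\cA$ and $b\in\cB$ the vector $b-a$ is null and future directed, and $T_a\cA$, $T_b\cB$, $b-a$ are mutually orthogonal. Hence
\begin{equation}\label{join}
J(a,b,\lambda):=(1-\lambda)a+\lambda b,\qquad0<\lambda<1,
\end{equation}
is an immersion with null tangent hyperplanes $(b-a)^\perp$.

The solution attached to the elliptic pair is the distance to a round $m$-sphere,
$$U_e(\xi,\eta):=\sqrt{(|\xi|-1)^2+|\eta|^2}.$$
For the parabolic pair, the image of $J$ is given by $0<s<1$ and $w=|\eta|^2/s-|\xi|^2/(1-s)$. Since $w=s-2\zeta$, this equation becomes
$$s(1-s)(s-2\zeta)-(1-s)|\eta|^2+s|\xi|^2=0.$$
If $\xi,\eta\ne0$, the cubic has roots $s_1<0<s_2<1<s_3$. By continuity its roots are always real, with $s_1\le0\le s_2\le1\le s_3$. Put
$$U_p(\xi,\eta,\zeta):=s_2-\zeta.$$
The root $s_2$ can be multiple only when it equals $0$ or $1$. It is so exactly on the paraboloids $\{\eta=0,\ 2\zeta=|\xi|^2\}$ and $\{\xi=0,\ 2\zeta=1-|\eta|^2\}$, which are the projections of $\cA$ and $\cB$. Elsewhere $U_p$ is analytic. It satisfies $|\nabla U_p|=1$ there, because over the dense set $\{\xi,\eta\ne0\}$ its graph is parametrised by $J$.

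Each of the two graphs contains all the segments $[a,b]$ of its pair. By Lemma~\ref{basic}(1), the functions fail to be differentiable exactly on the projections of $\cA$ and $\cB$. They are neither convex nor concave: for a convex $1$-Lipschitz function, two calibrated segments with different directions cannot arrive at one point, and for a concave one they cannot leave one point.
\end{ex}

\begin{dfn}
A solution is \emph{cyclidic} if its graph is the image of the graph of $U_e$ or $U_p$ under an element of $\cG$.
\end{dfn}

The fans of the previous section allow us to find a part of one of these pairs on the graph of any solution with a bounded ray.

\begin{prop}\label{quadrics}
Let $n=2m+1$, assume \eqref{Hm}, and suppose that $u$ has a bounded ray. After a transformation from $\cG$, one of the pairs of Example~\ref{models} satisfies $\Hm^m(\cA\cap\Gamma)>0$ and $\Hm^m(\cB\cap\Gamma)>0$.
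\end{prop}
\begin{proof}
Choose a level set $\Sigma=\{u=c\}\setminus S$ on which the points with bounded rays have positive measure. Almost all of them satisfy \eqref{two}, where now $n-m=m+1$. So Theorem~\ref{round} applies to $u$ and to $-u$. For almost every such $x$ we obtain closed round $m$-dimensional caps $C_\pm(x)\subset K_\pm(x)\setminus S$ centred at $x$, whose tangent spaces at $x$ are complementary in $T_x\Sigma$.

A transversal intersection in the $C^1$ manifold $\Sigma$ is stable. Thus any two caps contained in $\Sigma$ and close enough to $C_+(x)$ and $C_-(x)$ still meet. The space of pairs of caps is second countable, so countably many of the resulting product neighbourhoods cover all pairs $(C_+(x),C_-(x))$. One of them yields a set $Y\subset\Sigma$ of such points with $\Hm^{2m}(Y)>0$ and
$$K_+(x)\cap K_-(x')\ne\emptyset\qquad\text{for all }x,x'\in Y.$$
Let $A$ and $B$ be the subsets of $\widehat S$ lying over $e_-(Y)$ and $e_+(Y)$. By Lemma~\ref{basic}(2) each segment $[e_-(x'),e_+(x)]$ is calibrated. Therefore
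\begin{equation}\label{null}
b-a\text{ is null and future directed for all }a\in A,\ b\in B.
\end{equation}

Let $V_A$ and $V_B$ be the direction spaces of the affine hulls of $A$ and $B$, and let $\alpha$ and $\beta$ be their dimensions. Taking differences of the identity $q(b-a)=0$ in both variables gives $V_A\perp V_B$. Hence $\alpha+\beta\le2m+2$. We claim that
\begin{equation}\label{dims}
\alpha=\beta=m+1,\qquad\Hm^m(A)>0,\qquad\Hm^m(B)>0.
\end{equation}

The set $A$ has at least two points, since otherwise $Y$ would lie in a single round $m$-sphere. Two distinct points of $A$ are spacelike separated. Indeed, if they were null separated, Lemma~\ref{basic}(2) would prolong backwards a ray starting at the later one. So for $b\in B$ the polynomial $q(\,\cdot-b)$ does not vanish identically on the affine hull of $A$. Thus $A$ lies in a finite union of smooth manifolds of dimension at most $\alpha-1$. The same holds for $B$ and $\beta-1$.

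Each $x\in Y$ is the projection of the point at height $c$ on a segment $[a,b]$ with $a\in A$ and $b\in B$, and this point depends smoothly on $(a,b)$. Hence $\Hm^{2m}(A\times B)>0$. This forces $\alpha+\beta-2=2m$, together with $\Hm^{\alpha-1}(A)>0$ and $\Hm^{\beta-1}(B)>0$. Since $\Hm^{m+1}(\widehat S)=0$, neither $\alpha-1$ nor $\beta-1$ exceeds $m$. This proves \eqref{dims}, and in particular $V_B=V_A^\perp$.

Suppose first that $V_A\cap V_B=\{0\}$. One of the two spaces is spacelike. Reversing time if necessary, which exchanges the roles of $A$ and $B$, we may assume it is $V_A$. The two affine hulls meet in one point, which we take as the origin. Then \eqref{null} gives $q(a)+q(b)=0$. So $q$ is a positive constant on $A$, and a dilation makes it $1$. A Lorentz transformation preserving the direction of time takes $V_A$ to the $\xi$-space. Now $A\subset\cA$ and $B\subset\cB$ for the elliptic pair.

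Otherwise $V_A\cap V_B$ is a null line. Its complements in $V_A$ and $V_B$ are orthogonal spacelike subspaces of dimension $m$. Preserving the direction of time, we can take these to be the $\xi$-space and the $\eta$-space, and the null line to be the $w$-axis. After a translation, $A\subset\{\eta=0,\ s=0\}$ and $B\subset\{\xi=0,\ s=\sigma\}$ for some $\sigma$. Condition \eqref{null} gives $\sigma\ge0$ and
$$|\xi_a|^2+|\eta_b|^2=\sigma(w_b-w_a).$$
Since $\xi_a$ is not constant, $\sigma>0$, and a dilation makes $\sigma=1$. Then $w_a+|\xi_a|^2=w_b-|\eta_b|^2$ is a constant, which a translation in $w$ makes $0$. Now $A\subset\cA$ and $B\subset\cB$ for the parabolic pair. In both cases the assertion follows from \eqref{dims}.
\end{proof}

It remains to spread this information over the whole graph. Let $n=2m+1$ and let $\cA\subset\R^{n,1}$ be any smooth spacelike submanifold of dimension $m$. For $a\in\cA$ the space $(T_a\cA)^\perp$ is Lorentzian of dimension $m+2$. Therefore
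$$N_a:=\{\theta\in\mathbb{S}(0,1)\mid(\theta,1)\perp T_a\cA\}$$
is a round $m$-sphere. These spheres form a bundle $N\cA$ over $\cA$, and we put $E(a,\theta,t):=a+t(\theta,1)$.

\begin{lem}\label{spread}
Let $n=2m+1$ and assume \eqref{Hm}. Let $\cU\subset N\cA$ be an open set with connected fibres $\cU_a$. Let $T\colon\cU\to(0,\infty]$ be a continuous function such that $E$ is an immersion on $\{0<t<T(a,\theta)\}$. Call $\theta\in\cU_a$ \emph{full} if $E(a,\theta,t)\in\Gamma$ for $0\le t<T(a,\theta)$. Then for $\Hm^m$-almost every $a\in\cA$, if two directions in $\cU_a$ are full, all of them are.
\end{lem}
\begin{proof}
Since $E$ is an immersion, the set $D:=E^{-1}(\widehat S)\cap\{0<t<T\}$ is $\Hm^{m+1}$-null. By Eilenberg's inequality \cite[2.10.25]{Federer}, an $\Hm^{m+1}$-null set meets almost every fibre of a locally Lipschitz map to an $m$-manifold in an $\Hm^1$-null set. Thus the slice $D_a$ of $D$ is $\Hm^1$-null for almost every $a$. Points $a\notin\Gamma$ have no full directions. So it suffices to treat a density point $a=(z,u(z))$ of $\cA\cap\Gamma$ in $\cA$ with $\Hm^1(D_a)=0$.

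Every calibrated segment $[z,z+r\theta]$ with $|\theta|=1$ has $\theta\in N_a$. Indeed, $q(a'-a-r(\theta,1))\ge0$ for all $a'\in\cA\cap\Gamma$, with equality at $a'=a$. At a density point this forces the differential of the left side to vanish on $T_a\cA$.

Suppose that $\cU_a$ has two full directions. The set of full directions is closed in $\cU_a$, because $T$ is continuous. We show that it is open. Let $\theta$ be full, and let $\theta_1$ be another full direction. As $\Hm^1(D_a)=0$, there is a positive $r<\min\{T(a,\theta),T(a,\theta_1)\}$ with $z+r\theta\notin S$. The fan of $z$ of radius $r$ for $-u$ has at least two points and lies in $z+rN_a$. By Theorem~\ref{open}, the segment $[z,z+r\theta']$ is calibrated and $z+r\theta'\notin S$ for all $\theta'\in N_a$ near $\theta$.

Rays end only in $S$. Hence such a direction $\theta'$ is full unless it belongs to the projection of $D_a$ to $N_a$. That projection is $\Hm^1$-null, so it has empty interior. The full directions are thus dense near $\theta$, and being closed they contain a neighbourhood of $\theta$. The connectedness of $\cU_a$ ends the proof.
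\end{proof}

We can now prove the result announced in the introduction.

\begin{thm}\label{main}
Let $n\ge2$ and let $S\subset\R^n$ be a closed set with $\Hm^{\lceil n/2\rceil}(S)=0$. Let $u$ be differentiable on $\R^n\setminus S$ with $|\nabla u|=1$. Then the continuous extension of $u$ to $\R^n$ is convex or concave, or else $n$ is odd and $u$ is cyclidic.
\end{thm}
\begin{proof}
Hypothesis \eqref{Hm} holds with $m=\lfloor n/2\rfloor$. By Proposition~\ref{unbounded} we may assume that $u$ has a bounded ray. Corollary~\ref{count} then gives $n=2m+1$. By Lemma~\ref{lorentz} and Proposition~\ref{quadrics}, we may further assume that $\cA\cap\Gamma$ and $\cB\cap\Gamma$ have positive measure for one of the model pairs.

Assign to $(a,b)\in\cA\times\cB$ the element $(a,\theta)\in N\cA$ and the number $T>0$ for which $b-a=T(\theta,1)$. No chord or tangent of $\cB$ is null, so $(a,b)\mapsto(a,\theta)$ is an injective immersion between manifolds of dimension $2m$. Its image $\cU$ is open and has connected fibres. In the variables $(a,b,t/T)$ the map $E$ is the immersion \eqref{join}. If $a$ and $b$ lie in $\Gamma$, the corresponding direction is full. By Lemma~\ref{spread} there is $a\in\cA\cap\Gamma$ at which all directions of $\cU_a$ are full. Since $\Gamma$ is closed, $\cB\subset\Gamma$. The same argument with time reversed gives $\cA\subset\Gamma$. Hence $\Gamma$ contains the image of $J$.

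In the parabolic case this image projects onto a dense subset of $\R^n$, and so $u=U_p$.

In the elliptic case we apply Lemma~\ref{spread} once more. Take $\cU=N\cA$, which is the unit normal bundle of the sphere $\cA$ in $\R^n$. Let $T(a,\theta)=-1/\langle a,\theta\rangle$ if $\langle a,\theta\rangle<0$, and $T(a,\theta)=\infty$ otherwise. This is the focal distance of the sphere, so $E$ is an immersion for $0<t<T$. The directions with finite $T$ are already known to be full. Therefore all directions are full at almost every $a\in\cA$. The corresponding segments and half-lines are dense in the graph of $U_e$, and so $u=U_e$.
\end{proof}

\begin{rem}\label{conics}
Up to sign, additive constants and Euclidean similarities (with $u$ rescaled accordingly), the cyclidic solutions depend on one parameter. The elliptic pair is preserved by rotations in $\xi$ and by boosts in $(\eta,t)$. So only boosts in $(\xi_1,t)$ produce new solutions. Their singular sets are the focal quadrics
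$$\Big\{\eta=0,\ \frac{\xi_1^2}{\cosh^2\chi}+|\xi'|^2=1\Big\},\qquad\big\{\xi'=0,\ \xi_1=\sinh\chi\,\sqrt{1+|\eta|^2}\big\},$$
where $\xi=(\xi_1,\xi')$ and $\chi\ge0$. The parabolic pair is preserved by the maps that keep $s$ and send $(\xi,\eta,w)$ to
\begin{gather*}
\big(\xi+(1-s)v,\ \eta,\ w-2\langle v,\xi\rangle-(1-s)|v|^2\big),\\
\big(\xi,\ \eta+sv,\ w+2\langle v,\eta\rangle+s|v|^2\big),\qquad(\lambda\xi,\ \lambda\eta,\ \lambda^2w),
\end{gather*}
with $v\in\R^m$ and $\lambda>0$. They generate a subgroup of $\cG$ that is transitive on future timelike directions. So this pair gives a single solution.
\end{rem}

In three dimensions we obtain Friedel's law in a global form.

\begin{cor}
Let $u$ be an almost global solution in $\R^3$ that is neither convex nor concave. Then the set where $u$ is not differentiable consists of a circle and its axis, of an ellipse and one branch of its focal hyperbola, or of two focal parabolas. Outside this set $u$ is real analytic.
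\end{cor}
\begin{proof}
For $n=3$ we have $\lceil n/2\rceil=n-1$, so Theorem~\ref{main} applies. The rest is Remark~\ref{conics}.
\end{proof}

For distance functions the theorem takes the following shape. Recall that the \emph{medial axis} $M_X$ of a closed set $X$ consists of the points having more than one nearest point in $X$. For $n=3$ the statement is close to the results of \cite{Banchoff} and \cite{Kuiper}.

\begin{cor}
Let $X\subset\R^n$ be closed and nonempty, with $\Hm^{\lceil n/2\rceil}(X\cup\overline{M_X})=0$. Then $X$ is convex, or $n=2m+1$ and $X$ is a round $m$-sphere.
\end{cor}
\begin{proof}
Apply Theorem~\ref{main} to the distance function $u$ of $X$, with $S=X\cup\overline{M_X}$. Being nonnegative and nonconstant, $u$ is not concave. If it is convex, so is $X$.

Suppose that $u$ is cyclidic. Calibrated segments leave each point of the earlier quadric in several directions. By Lemma~\ref{basic}(2) none arrives there, so this quadric lies in $X\times\{0\}$. Among the four quadrics of Example~\ref{models}, only the sphere has a spacelike affine hull. Hence the earlier quadric is $X_0\times\{0\}$ for a round $m$-sphere $X_0$. The graph of $U_e$ is the boundary of the causal future of its sphere, and the same must then hold for $u$. Thus $u$ is the distance to $X_0$, and $X=X_0$.
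\end{proof}

We close with three examples which show that Theorem~\ref{main} cannot be improved in the obvious directions.

\begin{ex}[The exponent]\label{sharp}
Let $v$ be the distance in $\R^2$ to a nonempty compact convex set $C\subset(0,\infty)\times(-\infty,0)$. On the closed upper half-plane $v$ is a $C^1$ solution of the eikonal equation. Put
$$u(\xi,\eta):=v(|\xi|,|\eta|),\qquad\xi\in\R^{\lceil n/2\rceil},\quad\eta\in\R^{\lfloor n/2\rfloor}.$$
This is a $C^1$ solution outside $S=\{\xi=0\}\cup\{\eta=0\}$, a closed set of locally finite $\Hm^{\lceil n/2\rceil}$ measure. Since $\partial_2v>0$, the function $u$ has a convex kink along the whole subspace $\{\eta=0\}$. So it is neither concave nor cyclidic. Since $\partial_1v<0$ on the vertical axis, it has a concave kink along $\{\xi=0\}$, so it is not convex. Varying $C$ gives an infinite-dimensional family of such solutions in every dimension.
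\end{ex}

\begin{ex}[Convex solutions]
Let $n\ge3$. With the same $v$, the function $u(x_1,x')=v(x_1,|x'|)$ on $\R\times\R^{n-1}$ is convex, and it is a $C^1$ solution outside the $x_1$-axis. Thus the convex alternative in Theorem~\ref{main} is already infinite-dimensional when $S$ is a line.
\end{ex}

\begin{ex}[Closedness]\label{packing}
This is the packing of focal conic domains considered in \cite{Bidaux}. Remove from a plane in $\R^3$ a family of disjoint open discs covering almost all of it, and let $X$ be the closed set that remains. The distance to $X$ is differentiable, with unit gradient, outside the union of $X$ and the axes of the discs. This union is $\Hm^2$-null but not closed. The function is neither convex nor concave, and it is not cyclidic, since it is singular along infinitely many parallel lines.
\end{ex}

\begin{thebibliography}{99}

\bibitem{AAC}
G.~Alberti, L.~Ambrosio, and P.~Cannarsa.
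\newblock On the singularities of convex functions.
\newblock {\em Manuscripta Math.}, 76:421--435, 1992.

\bibitem{ACMK}
G.~P. Alexander, B.~G. Chen, E.~A. Matsumoto, and R.~D. Kamien.
\newblock Power of the Poincar\'e group: elucidating the hidden symmetries in focal conic domains.
\newblock {\em Phys. Rev. Lett.}, 104:257802, 2010.

\bibitem{Banchoff}
T.~F. Banchoff.
\newblock The spherical two-piece property and tight surfaces in spheres.
\newblock {\em J. Differential Geom.}, 4:193--205, 1970.

\bibitem{Bialozyt}
A.~Bia{\l}o\.zyt.
\newblock The tangent cone, the dimension and the frontier of a medial axis.
\newblock arXiv:2003.10436, 2020.

\bibitem{Bidaux}
R.~Bidaux, N.~Boccara, G.~Sarma, L.~de~S\`eze, P.~G. de~Gennes, and O.~Parodi.
\newblock Statistical properties of focal conic textures in smectic liquid crystals.
\newblock {\em J. Physique}, 34:661--672, 1973.

\bibitem{BI}
P.~Bochard and R.~Ignat.
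\newblock Kinetic formulation of vortex vector fields.
\newblock {\em Anal. PDE}, 10:729--756, 2017.

\bibitem{CC}
L.~A. Caffarelli and M.~G. Crandall.
\newblock Distance functions and almost global solutions of eikonal equations.
\newblock {\em Comm. Partial Differential Equations}, 35:391--414, 2010.

\bibitem{CR}
T.~E. Cecil and P.~J. Ryan.
\newblock Focal sets, taut embeddings and the cyclides of Dupin.
\newblock {\em Math. Ann.}, 236:177--190, 1978.

\bibitem{CIL}
M.~G. Crandall, H.~Ishii, and P.-L. Lions.
\newblock User's guide to viscosity solutions of second order partial differential equations.
\newblock {\em Bull. Amer. Math. Soc.}, 27:1--67, 1992.

\bibitem{Federer}
H.~Federer.
\newblock {\em Geometric Measure Theory.}
\newblock Springer, 1969.

\bibitem{FG}
G.~Friedel and F.~Grandjean.
\newblock Observations g\'eom\'etriques sur les liquides \`a coniques focales.
\newblock {\em Bull. Soc. Fr. Min\'eral.}, 33:409--465, 1910.

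\bibitem{Ignat}
R.~Ignat.
\newblock A short proof of the $\mathcal{C}^{1,1}$ regularity for the eikonal equation.
\newblock arXiv:2409.05204, 2024.

\bibitem{IT}
J.~Itoh and M.~Tanaka.
\newblock The dimension of a cut locus on a smooth Riemannian manifold.
\newblock {\em Tohoku Math. J.}, 50:571--575, 1998.

\bibitem{JOP}
P.-E. Jabin, F.~Otto, and B.~Perthame.
\newblock Line-energy Ginzburg--Landau models: zero-energy states.
\newblock {\em Ann. Sc. Norm. Super. Pisa Cl. Sci. (5)}, 1:187--202, 2002.

\bibitem{Kuiper}
N.~H. Kuiper.
\newblock Taut sets in three space are very special.
\newblock {\em Topology}, 23:323--336, 1984.

\bibitem{Maxwell}
J.~C. Maxwell.
\newblock On the cyclide.
\newblock {\em Quart. J. Pure Appl. Math.}, 9:111--126, 1868.

\bibitem{Mises}
R.~von Mises.
\newblock La base g\'eom\'etrique du th\'eor\`eme de M.~Mandelbrojt sur les points singuliers d'une fonction analytique.
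\newblock {\em C. R. Acad. Sci. Paris}, 205:1353--1355, 1937.

\bibitem{MT}
T.~Miura and M.~Tanaka.
\newblock Delta-convex structure of the singular set of distance functions.
\newblock arXiv:2204.10449, 2022.

\bibitem{Pinkall}
U.~Pinkall.
\newblock Dupin hypersurfaces.
\newblock {\em Math. Ann.}, 270:427--440, 1985.

\end{thebibliography}
\end{document}
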